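\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\sw}{\mathsf w}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ctex}[thm]{Counterexample}
\numberwithin{equation}{section}

\begin{document}
\title[Anderson--Bernoulli model with power-law hopping]{Localization at arbitrary disorder for the Anderson--Bernoulli model with power-law hopping on $\Z$}
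\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson--Bernoulli model on $\Z$ with hopping that decays like $|n|^{-r}$, where $r$ exceeds an absolute constant. For almost every such hopping and for every disorder strength, we prove that the spectrum is almost surely pure point outside a deterministic closed set of Lebesgue measure zero. In particular, the eigenvalues are dense in the spectrum. The exceptional set stays away from a nondegenerate spectral edge. For every hopping with this decay, we show that the continuous spectrum is carried by a deterministic null set. The results hold for all bounded nonconstant i.i.d.\ potentials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Anderson \cite{And58} proposed the operator $\Delta+\lambda V$ on $\ell^2(\Z^d)$, with $V$ an i.i.d.\ potential, as a model for an electron in a disordered solid. When the law of $V$ is regular, localization follows at large disorder and near the spectral edges from multi-scale analysis (MSA) \cite{FS83,vDK89} or from fractional moments \cite{AM93}.

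A Bernoulli potential has no such regularity. On $\Z$, Carmona, Klein and Martinelli \cite{CKM87} used transfer matrices to prove localization at all energies and all $\lambda>0$. In higher dimensions, Bourgain \cite{Bou04} and Bourgain--Kenig \cite{BK05} developed an MSA in which the Wegner estimate is proved scale by scale. It has given edge localization on $\Z^2$ \cite{DS20}, on $\Z^3$ \cite{LZ22}, and recently on every $\Z^d$ \cite{LLZ26}.

When $\Delta$ is replaced by a hopping of infinite range, transfer matrices are lost even on $\Z$. Yeung and Oono \cite{YO87} observed localization numerically for exponential, sub-exponential and power-law hopping, with both uniform and Bernoulli potentials. For regular laws the power-law case is now well understood. Localization at large disorder is proved in \cite{AM93,Shi21,JS26b}. For the hopping $|n|^{-r}$ on $\Z$ it holds at every disorder: this is due to Jak\v si\'c--Molchanov \cite{JM99} for $r>8$, and to Jiang--Shi \cite{JS26a} for $r>3/2$ and uniform potentials. All these proofs average over the single-site law.

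For Bernoulli variables, Liu, Shi and Zhang treated alloy-type potentials in \cite{LSZ25}. In \cite{LSZ26}, which is the starting point of this paper, they proved localization near the spectral edge for on-site Bernoulli potentials on $\Z$ when the hopping has a rational symbol. Such a hopping decays exponentially, and its eigenvalue equation reduces to one of finite range. They left the power-law case open, even near the edge.

Here we treat power-law hopping at every disorder strength, on an open set of energies of full measure. As far as we know, this is the first localization theorem for on-site Bernoulli potentials with power-law hopping. The proof has two main ingredients.

The first supplies the initial scales without any small parameter. For almost every energy, the boundary value $G(x,x;E+i0)$ is a measurable function of the potential, so a distant site $y$ has little influence on it. That influence is essentially $G(x,y;E+i0)^2$, and hence the Green's function decays. This use of measurability is in the spirit of Kotani's theory \cite{Kot89}.

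The second is a polynomial Wegner estimate valid at \emph{every} energy of a small interval. The tail of the hopping makes a resonant state visible, with polynomial amplitude, at distant sites. We use many distant annuli, and each of them gains a negative power of the scale. The gain comes from a matrix form of the influence bound used by Bourgain \cite{Bou04}. Distant layers of discrete disorder were used earlier to smooth eigenvalue distributions by Chulaevsky \cite{Chu16}, for long-range potentials, and by Imbrie \cite{Imb21}, at large disorder.

\subsection{Main results}
Consider on $\ell^2(\Z)$ the operator
\begin{equation}\label{model}
H=T+\lambda V,\qquad T(m,n)=f(m-n),\qquad \lambda>0.
\end{equation}
The $V(n)$ are i.i.d., bounded and not almost surely constant. The main example is $\P(V(n)=0)=\P(V(n)=1)=\frac12$. Write $\jp n=1+|n|$ and $\hat f(\theta)=\sum_n f(n)e^{2\pi in\theta}$. Almost surely the spectrum of $H$ is
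\[
\Sigma=\operatorname{range}(\hat f)+\lambda\operatorname{supp}V(0).
\]
Throughout, $r\ge r_0$, where $r_0$ is an absolute constant. We use two assumptions.
\begin{itemize}
\item[\textbf{(A1)}] $f$ is real and even, and $|f(n)|\le C_T\jp n^{-r}$.
\item[\textbf{(A2)}] There are $c_T>0$ and $\chi:\mathbb N\to[-1,1]$ with the following property. For every $\eps>0$, all large $N$, every interval $J\subset[N,2N]$ with $\#J\ge N^\eps$, and every $h\ne0$ with $\dist(J+h,0)\ge\eps N$,
\[
\Big|\sum_{n\in J}\chi(n)f(n)\Big|\ge c_T(\#J)N^{-r},\qquad
\Big|\sum_{n\in J}\chi(n)f(n+h)\Big|\le(\#J)^{2/3}N^{-r}.
\]
\end{itemize}
Assumption \textbf{(A2)} says that the tail of $f$ can be told apart from its translates. It holds for almost every hopping, in the following sense.

\begin{lem}\label{typical}
Let $f_0$ satisfy \textup{\textbf{(A1)}}, and let $\xi_1,\xi_2,\dots$ be i.i.d., bounded, centered and not identically zero. Then for almost every $\xi$, the hopping $f(n)=f_0(n)+\xi_{|n|}|n|^{-r}$ $(n\neq0)$ satisfies \textup{\textbf{(A1)}} and \textup{\textbf{(A2)}}.
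\end{lem}

Examples are $f(n)=\pm|n|^{-r}$ with almost any choice of signs, and $f(n)=(1+\xi_{|n|})|n|^{-r}$ with $\xi$ arbitrarily small. The hopping is fixed once and for all and is translation invariant. Only $V$ is random in what follows.

\begin{thm}\label{main}
Assume \textup{\textbf{(A1)}} and \textup{\textbf{(A2)}}. For every $\lambda>0$ there is a deterministic closed set $Z\subset\R$ of Lebesgue measure zero such that, almost surely, $H$ has pure point spectrum in $\R\setminus Z$, and each eigenfunction with eigenvalue outside $Z$ satisfies $|\psi(x)|\le C_\psi\jp x^{-r/4}$. In particular, the eigenvalues are dense in $\Sigma$.
\end{thm}

\begin{thm}\label{edge}
Assume in addition that, for some $C,c>0$ and all $t>0$, the set $\{\theta\in[0,1]:\hat f(\theta)\le\min\hat f+t\}$ has measure at most $Ct^c$. Then $Z$ can be chosen disjoint from $[\min\Sigma,\min\Sigma+\delta]$ for some $\delta>0$.
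\end{thm}

The extra condition holds, for instance, if $f(n)<0$ for all $n\ne0$. Without \textbf{(A2)} we obtain a weaker statement.

\begin{thm}\label{every}
Assume only \textup{\textbf{(A1)}}. For every $\lambda>0$ there is a deterministic Borel set $Z'$ of Lebesgue measure zero such that, almost surely, $H$ has pure point spectrum in $\R\setminus Z'$. Consequently $H$ has no absolutely continuous spectrum, and its spectrum is pure point in any interval on which the density of states measure is absolutely continuous.
\end{thm}

\begin{rmk}
Three things are not proved here.

(1) We do not show that $Z$ is empty, so singular continuous spectrum inside $Z$ is not excluded.

(2) The proof gives $r_0=10^{15}$. We have not tried to optimize it, and the exponent $r=3$ of \cite{YO87} is not covered.

(3) The smooth hopping $|n|^{-r}$ violates \textbf{(A2)}; see Counterexample \ref{smooth}. For it, and for faster decaying hoppings, we only have Theorem \ref{every}, which by itself does not produce eigenvalues.
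\end{rmk}

\subsection{Organization of the paper}
Section \ref{s:quc} contains the unique continuation estimate, the only place where \textbf{(A2)} enters directly. Section \ref{s:initial} proves a large deviation theorem (LDT) for the Green's function at almost every energy. Section \ref{s:large} shows that such an estimate on a finite range of scales propagates to all larger scales. Section \ref{s:loc} deduces the main theorems. The appendices contain two coupling lemmas, an anti-concentration lemma, and the proof of Lemma \ref{typical}.

\subsection{Notations}
\begin{itemize}
\item From now on $\lambda$ is absorbed into $V$. Energies lie in the fixed interval $I_0=\{|E|\le\|T\|+\|V\|_\infty+1\}$.
\item Constants in $\lesssim$ and $\gtrsim$, and the meaning of ``large'', may depend on $T$, $r$ and the law of $V$. They do not depend on $E\in I_0$ or on the scale. We write $A\ll B$ if $A/B\to0$ as the scale grows.
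\item An $L$-interval is a set of $L$ consecutive integers. $H_\La$ is the restriction of $H$ to $\ell^2(\La)$, and $G_\La=G_\La(E)=(H_\La-E)^{-1}$.
\item We fix $\rho>0$ such that $\P(|V(0)-t|\ge\rho)\ge\rho$ for all $t\in\R$. To \emph{resample} $V(x)$ is to replace it by an independent copy.
\item We set $b=r/100$, $s=r/3$, $p=10^{-5}r$ and $K=\lceil r\rceil$.
\item If $Q\subset\La$ and $(H_\La-E)u=0$ on $Q$, Poisson's formula reads
\begin{equation}\label{poisson}
u(x)=-\sum_{w\in Q,\ z\in\La\setminus Q}G_Q(x,w)f(w-z)u(z),\qquad x\in Q.
\end{equation}
\end{itemize}

\section{The quantitative unique continuation principle}\label{s:quc}

Under \textbf{(A2)}, a solution that is large at one point is of size $N^{-r}$ on short intervals at distance $N$, up to two explicit errors. Given an integer $j$, write $J_k(m)=[m-kj,m+kj]\cap\Z$.

\begin{thm}\label{quc}
Assume \textup{\textbf{(A1)}} and \textup{\textbf{(A2)}}. Fix $\eps\in(0,1)$, let $N$ be large, and let $j\ge N^\eps$. Suppose that $\La$ is finite, $J_2(m)\subset\La$, $y_0\in\La$ and $J_1(m)-y_0\subset\pm[N,2N]$. If $(H_\La-E)u=0$ on $J_1(m)$, then
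\[
j^{-1/2}\|u\|_{\ell^2(J_2(m))}\ge cN^{-r}|u(y_0)|-Cj^{-1/3}N^{-r}\|u\|_{\ell^1}-Cj^{1-r}\max_{\dist(y,J_1(m))<\eps N}|u(y)|.
\]
\end{thm}

\begin{proof}
Let $\varphi(x)=\chi(|x-y_0|)\one_{J_1(m)}(x)$ and $g=(H_\La-E)\varphi$. Then $\sum_yg(y)u(y)=0$. We split this sum into three parts.

The sites of $J_2(m)$ contribute at most $Cj^{1/2}\|u\|_{\ell^2(J_2(m))}$.

Outside $J_2(m)$ we have $g=T\varphi$ and $\sum_{y\notin J_2(m)}|g(y)|\lesssim j^{2-r}$. We use this for the sites with $\dist(y,J_1(m))<\eps N$.

For the remaining $y$, evenness of $f$ shows that $g(y)$ is a sum of the form appearing in \textbf{(A2)}, with $h=\pm(y_0-y)$. Thus $|g(y_0)|\gtrsim jN^{-r}$, while $|g(y)|\lesssim j^{2/3}N^{-r}$ for $y\ne y_0$.

Adding the three parts and dividing by $j$ gives the result.
\end{proof}

\begin{ctex}\label{smooth}
Let $f(n)=|n|^{-r}$ and $u=\delta_0-\delta_1$. Then $Tu(n)=O(|n|^{-r-1})$, whereas \textbf{(A2)} would give $|\sum_{n\in J}\chi(n)Tu(n)|\gtrsim(\#J)N^{-r}$. So \textbf{(A2)} fails. A $k$-th difference of $\delta_0$ has field $O(|n|^{-r-k})$, so for this hopping no fixed power bounds the far field of a finite source from below.
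\end{ctex}

\section{The initial scales: almost every energy}\label{s:initial}

\begin{Def}
An $L$-interval $Q$ is \emph{$(E,a)$-good} if
\[
\|G_Q(E)\|\le aL^b,\qquad |G_Q(E)(x,y)|\le aL^{-s}\quad\text{for }|x-y|\ge L/10.
\]
It is \emph{good} (at $E$) if it is $(E,1)$-good, and \emph{bad} otherwise. We write $\mathbf P_L(E)$ for the statement that an $L$-interval is bad at $E$ with probability at most $L^{-p}$.
\end{Def}

By the resolvent identity, for $a\le1$,
\begin{equation}\label{stable}
Q\text{ is }(E,a)\text{-good and }|E'-E|\le\tfrac14L^{-2b-s}\quad\Longrightarrow\quad Q\text{ is }(E',2a)\text{-good}.
\end{equation}

\begin{thm}[LDT for the initial scales]\label{initial}
Assume \textup{\textbf{(A1)}}. For almost every $E\in I_0$ and all $L\ge L(E)$, an $L$-interval is $(E,\frac12)$-good with probability at least $1-L^{-p}$.
\end{thm}

\begin{proof}
We use two bounds that hold for each fixed potential. The first is the classical weak-$L^1$ bound for Borel transforms (see \cite{AW15}). It implies that for every $\La\subset\Z$ the limits $G_\La(E+i0)(x,y)$ exist for almost every $E$, and
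\begin{equation}\label{kolm}
\int_{I_0}|G_\La(E+i\eta)(x,y)|^{3/4}\,dE\lesssim1\qquad\text{uniformly in }\La,\ x,\ y,\ \eta\ge0.
\end{equation}
The second is elementary:
\begin{equation}\label{count}
\big|\{E:\|G_\La(E)\|>B\}\big|\le2\,\#\La/B.
\end{equation}

Let $q=r/2-1$, let $\sw_c$ be multiplication by $\jp{x-c}^{-q}$, and set
\[
X_\La(u,v)=\|\sw_uG_\La\sw_v\|,\qquad \tau(\La)=X_\La(u,v)\ \text{ when }\La=(u,v].
\]
Bounding the norm by the sum of the entries and using \eqref{kolm}, we get
\begin{equation}\label{tight}
\int_{I_0}X_\La(u,v)^{1/2}\,dE\lesssim1.
\end{equation}
Let $\Gamma_c$ be the part of $T$ that connects $(-\infty,c]$ with $(c,\infty)$. For $x\le c<y$ we have $|f(x-y)|\lesssim\jp{x-c}^{-r/2}\jp{y-c}^{-r/2}$. Hence
\begin{equation}\label{factor}
\Gamma_c=\sw_c\widetilde\Gamma_c\sw_c,\qquad\|\widetilde\Gamma_c\|\lesssim1.
\end{equation}

\medskip\noindent\textbf{(Step 1: distant sites have small influence.)}
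Let $G_+$ be the Green's function of $(0,\infty)$ at $E+i0$. We work with the finite measure $dE\otimes\P$, $E\in I_0$. Fix $x$ and put $\Phi=G_+(x,x)$. Let $\Phi^y$ be its value after $V(y)$ is resampled, and let $\Delta_y$ be the change in $V(y)$.

The measurable function $\Phi$ can be approximated in measure by functions of $E$ and finitely many $V(n)$. Since resampling preserves the measure, $\Phi^y-\Phi\to0$ in measure as $y\to\infty$. As $T$ is real and symmetric, the rank-one formula gives
\[
\Delta_y\,G_+(x,y)^2=(\Phi-\Phi^y)\big(1+\Delta_yG_+(y,y)\big).
\]
By \eqref{kolm}, the last factor is bounded in measure uniformly in $y$. Given $(E,V)$, we have $|\Delta_y|\ge\rho$ with probability at least $\rho$. Hence $G_+(x,y)\to0$ in measure. Using \eqref{kolm} again,
\begin{equation}\label{soft}
m(x,y):=\int_{I_0}\E|G_+(x,y)|^{1/2}\,dE\longrightarrow0\qquad(y\to\infty).
\end{equation}
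Also by \eqref{kolm}, $m$ is bounded and is the limit as $\eta\downarrow0$ of the same integral at $E+i\eta$.

Let $\La=(0,D]$. At the energy $E+i\eta$, the resolvent identity and \eqref{factor} give
\[
\tau(\La)\le X_{(0,\infty)}(0,D)\big(1+CX_\La(D,D)\big).
\]
Apply the Cauchy--Schwarz inequality and \eqref{tight}, and let $\eta\downarrow0$ with Fatou's lemma. We obtain
\begin{equation}\label{softtau}
\Big(\int_{I_0}\E\,\tau((0,D])^{1/4}\,dE\Big)^2\lesssim\sum_{x,y>0}\jp x^{-q/2}\jp{y-D}^{-q/2}m(x,y).
\end{equation}
By \eqref{soft} and dominated convergence, the right side tends to $0$ as $D\to\infty$.

\medskip\noindent\textbf{(Step 2: a product inequality.)}
Cut a finite interval $\La$ into $\La^-=\La\cap(-\infty,c]$ and $\La^+=\La\cap(c,\infty)$. Suppose that $u+D\le c\le v-D$ and that $\|G_\La\|,\|G_{\La^\pm}\|\le B$. We have
\[
G_\La=G_\La\one_{\La^-}+G_{\La^+}-G_\La\Gamma_cG_{\La^+}.
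\]
Moreover $\sw_v\le D^{-q}$ on $\La^-$ and $\sw_u\le D^{-q}$ on $\La^+$. With \eqref{factor} this gives the first inequality below, and the second is its mirror image:
\begin{align}
X_\La(u,v)&\lesssim X_\La(u,c)\,X_{\La^+}(c,v)+D^{-q}B,\label{prod1}\\
X_\La(u,v)&\lesssim X_{\La^-}(u,c)\,X_\La(c,v)+D^{-q}B.\label{prod2}
\end{align}

Now take $\La=(0,7D]$. Let $Q_1=(c_1,c_1']$ and $Q_2=(c_2,c_2']$, with $c_1<c_2$, be two of the three intervals $(D,2D]$, $(3D,4D]$, $(5D,6D]$. Put $\La_i=(c_i,7D]$. Apply \eqref{prod1}, \eqref{prod2}, \eqref{prod1}, \eqref{prod2} at the cuts $c_1,c_1',c_2,c_2'$, in this order. The result is
\begin{equation}\label{prod3}
\tau(\La)\lesssim X_\La(0,c_1)\,X_{\La_1}(c_1',c_2)\,X_{\La_2}(c_2',7D)\;\tau(Q_1)\,\tau(Q_2)+D^{-q}B^4.
\end{equation}
Here $B\ge1$ bounds $\|G_{\La'}\|$ for all intervals $\La'=(kD,k'D]\subset\La$.

\medskip\noindent\textbf{(Step 3: from small to polynomially small.)}
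Fix a small $\delta_0>0$ and then a large $D_0$, with $D_0^{-0.4r}\le\delta_0$. Define
\[
D_k=7^kD_0,\qquad\delta_{k+1}=\max\big(\delta_k^{3/2},D_{k+1}^{-0.4r}\big),\qquad\pi_k(E)=\P\big(\tau((0,D_k])>\delta_k\big).
\]
Then $D_k^{-0.4r}\le\delta_k\le7^{-k}\delta_0$, and $\delta_k=D_k^{-0.4r}$ for all large $k$.

Take $D=D_k$ and $B=D_k^{r/50}$ in \eqref{prod3}. Let $\sigma_k(E)$ be the probability that $B$ fails to bound the norms there, or that one of the three $X$-factors exceeds $\delta_k^{-1/9}$ for some choice of $Q_1,Q_2$. Outside this event, if two of the three intervals have $\tau\le\delta_k$, then
\[
\tau(\La)\le C\delta_k^{5/3}+CD_k^{1-0.42r}\le\delta_{k+1}.
\]
By independence and translation invariance, $\pi_{k+1}\le3\pi_k^2+\sigma_k$. By \eqref{tight} and \eqref{count},
\[
\int_{I_0}\sigma_k\,dE\lesssim\delta_k^{1/18}+D_k^{1-r/50}\lesssim\delta_k^{1/25}.
\]
So outside a set of energies of measure $O(\delta_0^{1/50})$ we have $\sigma_k\le\delta_k^{1/50}$ for all $k$. If $D_0$ is large enough, \eqref{softtau} gives $\pi_0\le\delta_0^{1/100}$ outside a further set of measure $\delta_0$.

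For the remaining energies, $\pi_k\le\delta_k^{1/100}$ for all $k$ by induction, because $4\delta_k^{1/50}\le\delta_k^{3/200}\le\delta_{k+1}^{1/100}$. Since $\delta_0$ is arbitrary, for almost every $E$ there is a $D_0$ such that
\begin{equation}\label{opaque}
\P\big(\tau((0,D_k])>D_k^{-0.4r}\big)\le D_k^{-r/250}\qquad\text{for all large }k.
\end{equation}

\medskip\noindent\textbf{(Step 4: all large scales.)}
Let $\La$ be an $L$-interval. Let $\beta_L(E)$ be the probability that some subinterval $\La'$ has $\|G_{\La'}\|>L^b/2$. By \eqref{count}, $\int_{I_0}\sum_LL^p\beta_L\,dE<\infty$. Thus for almost every $E$ we have $\beta_L(E)\le L^{-p}/2$ for large $L$.

Choose $D=D_k\in(L/700,L/100]$. By \eqref{opaque}, with probability at least $1-L^{-p}/2$, all intervals $(c,c+D]\subset\La$ with $c\in D\Z$ have $\tau\le D^{-0.4r}$. If $y-x\ge L/10$, one of them satisfies $x+D\le c\le y-2D$. On both events, \eqref{prod1} at $c$ and \eqref{prod2} at $c+D$ give
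\[
|G_\La(x,y)|\le X_\La(x,y)\lesssim L^{2b}\big(D^{-0.4r}+D^{-q}\big)\ll L^{-s}.\qedhere
\]
\end{proof}

\section{The large scales: multi-scale analysis}\label{s:large}

A Bernoulli model may have singular spectral measures, so a statement about almost every energy does not yield eigenvalues. We now show that finitely many scales suffice, which turns Theorem \ref{initial} into an open condition on $E$. Set $\kappa=10^{-8}/p$.

\begin{thm}[LDT for the large scales]\label{large}
Assume \textup{\textbf{(A1)}} and \textup{\textbf{(A2)}}. There is an $L_*$ with the following property. If $E\in I_0$, $L_0\ge L_*$, and $\mathbf P_L(E)$ holds for $L_0\le L\le L_0^{1/\kappa}$, then $\mathbf P_L(E)$ holds for all $L\ge L_0$.
\end{thm}

\subsection{Proof of LDT for large scales}
We argue by induction on $L>L_0^{1/\kappa}$. Let $\La$ be an $L$-interval, and define
\[
R=L^{1/400},\quad D=\lfloor R^{1/2}\rfloor,\quad j=\lfloor L^{10^{-8}}\rfloor,\quad\ell=\lfloor L^{10^{-9}}\rfloor,\quad\ell'=\lfloor j^{3/p}\rfloor,\quad\Theta=j^{3000}.
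\]
Since $p\ge10^{10}$, for large $L$ these satisfy
\begin{equation}\label{scales}
L^\kappa\le\ell'\le\ell,\qquad\ell^{10}\le j,\qquad\ell^p\gtrsim L^{10},\qquad(\ell')^b\le\Theta,\qquad\Theta^7\le R^{1/8}.
\end{equation}
In particular $\mathbf P_\ell(E)$ and $\mathbf P_{\ell'}(E)$ hold.

Let $\cA_0$ be the event that $\La$ does not contain $K+1$ disjoint bad $\ell$-intervals. By independence,
\begin{equation}\label{few}
\P(\cA_0^c)\le(L\ell^{-p})^{K+1}\lesssim L^{-9(K+1)}.
\end{equation}
Take the union of the bad $\ell$-intervals in $\La$, and add to it every component of its complement in $\La$ that is shorter than $\ell$. Call the result the \emph{core} $\cC$, and put $\cM=\La\setminus\cC$. On $\cA_0$, the core has at most $K$ components and $\#\cC\lesssim\ell$. Lemma \ref{coupling} applies to $\cM$ and gives
\begin{equation}\label{medium}
|G_\cM(x,y)|\lesssim\ell^b\jp{(x-y)/\ell}^{-r},\qquad\|G_\cM\|\lesssim\ell^{b+1}.
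\end{equation}

\begin{claim}[Wegner estimate]\label{wegner}
$\P(\|G_\La\|>L^b)\le L^{-p}/2$.
\end{claim}

Assume the claim, and suppose that $\cA_0$ holds and $\|G_\La\|\le L^b$. Let $|x-y|\ge L/10$. Strictly between $x$ and $y$ there is an interval $I\subset\cM$ with $\#I\gtrsim L$. Cut $\Z$ at the midpoint of $I$, and let $\Pi$ be the indicator of the side containing $x$.

The function $g=L^{-b}G_\La\delta_y$ is bounded by $1$ and solves the equation on $I$. Since $\Pi\delta_y=0$, we have $(H_\La-E)\Pi g=\one_\La[T,\Pi]g$. By Lemma \ref{cut}, $|g(x)|\le L^bL^{-3r/4}$. Hence $|G_\La(x,y)|\le L^{2b-3r/4}\le L^{-s}$, and $\La$ is good. With \eqref{few}, this proves $\mathbf P_L(E)$. \qed

\subsection{The Wegner estimate}
\begin{proof}[Proof of Claim \ref{wegner}]
The proof has five steps.

\medskip\noindent\textbf{(Step 1: free blocks.)}
Consider the points $m\in D\Z$ with $J_3(m)\subset\La$, where $J_k(m)=[m-kj,m+kj]\cap\Z$. Call $m$ \emph{regular} if all $\ell$-intervals and all $\ell'$-intervals in $J_3(m)$ are good. Call $m$ \emph{flexible} if it is regular and, for each $x\in J_2(m)$, resampling $V(x)$ destroys regularity with probability at most $\rho/2$. Both properties depend only on $V|_{J_3(m)}$.

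We have $\P(m\text{ is not regular})\lesssim j(\ell')^{-p}\lesssim j^{-2}$. By Markov's inequality, $\P(m\text{ is not flexible})\lesssim j^{-1}$. Let $\cA_1$ be the event that every interval $I\subset\La$ with $\#I\ge R/(4K)$ contains $J_3(m)$ for at least $\#I/(4D)$ flexible points $m$. By independence, $\P(\cA_1^c)\le L^2e^{-cR^{1/2}}$.

Condition on the set of regular points, and on $V$ outside the union of the blocks $J_2(m)$ with $m$ regular. The variables $\zeta_m=V|_{J_2(m)}$, $m$ regular, are then independent, and each is conditioned only on $m$ being regular. An $\ell$-interval that meets $J_2(m)$ lies in $J_3(m)$. So the conditioning determines $\cA_0$ and $\cC$. We may assume that $\cA_0$ holds, and by \eqref{medium} that $\cC\ne\varnothing$.

Let $M=\lfloor r/20\rfloor$. For $1\le i\le M$ define
\[
R_i=R^{1+2i/r},\qquad w_i=\Theta^4R_i^{-2r},
\]
\[
\cJ_i=\big\{m\text{ regular}:\ R_i/(8K)\le\dist(J_3(m),\cC)\le3R_i\big\}.
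\]
Then $R_i\le R^{1.1}$, $w_{i+1}=R^{-4}w_i$ and $\#\cJ_i\lesssim R_i/D$. The sets $\cJ_i$ are disjoint for large $L$. We condition further on all $\zeta_m$ with $m\notin\bigcup_i\cJ_i$.

Call a potential \emph{admissible} if it is consistent with all this conditioning. The bounds \eqref{medium} hold for every admissible potential.

\medskip\noindent\textbf{(Step 2: solutions outside the core.)}
Fix an admissible potential. Let $\psi\in\ell^2(\La)$ satisfy $\|\psi\|=1$ and $(H_\La-E)\psi=0$ on $\cM$. Put $d(x)=\dist(x,\cC)$ and $S=\{x\in\La:d(x)\le\ell^2\}$. By \eqref{poisson} on $\cM$ and \eqref{medium},
\begin{equation}\label{weak}
|\psi(x)|\lesssim\ell^{b+2}\jp{d(x)/\ell}^{-r}.
\end{equation}
So $\sum_{x\notin S}|\psi(x)|\ll1$. Since $\#S\lesssim\ell^2$, it follows that
\begin{equation}\label{l1}
\|\psi\|_{\ell^1}\lesssim\ell,\qquad\max_S|\psi|\gtrsim\ell^{-1}.
\end{equation}

Now let $m\in\cJ_i$ and $\eps=1/(16K)$. We claim that
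\begin{equation}\label{upper}
|\psi(x)|\lesssim\Theta j^2R_i^{-r},\qquad|G_\cM(x,y)|\lesssim\Theta\qquad\text{for }x,y\in J_2(m).
\end{equation}
Put $J=J_3(m)$. Lemma \ref{coupling} at scale $\ell'$ gives $|G_J(x,w)|\lesssim\Theta\jp{(x-w)/\ell'}^{-r}$. For $x\in J_2(m)$ and $z\notin J$, let $P(x,z)=\sum_{w\in J}|G_J(x,w)f(w-z)|$. Since $|x-z|>j$, \eqref{scales} gives
\[
\sum_{z\notin J}P(x,z)\lesssim\Theta\ell^{r+1}j^{1-r}\le j^{-r/2}.
\]
If $|x-z|\ge\eps R_i$, we also have $P(x,z)\lesssim\Theta jR_i^{-r}$.

Apply \eqref{poisson} on $J$. The sites with $|x-z|\ge\eps R_i$ contribute $O(\Theta jR_i^{-r}\|\psi\|_{\ell^1})$. The other sites have $d(z)\ge\eps R_i$, so by \eqref{weak} they contribute $O(j^{-r/2}\ell^{b+2+r}R_i^{-r})\ll R_i^{-r}$. This proves the first bound in \eqref{upper}. For the second, the resolvent identity gives
\[
|G_\cM(x,y)|\le|G_J(x,y)|+\sum_{z\in\cM\setminus J}P(x,z)|G_\cM(z,y)|\lesssim\Theta+j^{-r/2}\ell^b.
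\]

Finally, suppose that $|\psi(y_0)|\gtrsim\ell^{-1}$ and $J_3(m)-y_0\subset\pm[R_i,2R_i]$. Apply Theorem \ref{quc} with $N=R_i$ and the same $\eps$. By \eqref{l1} and \eqref{weak}, its two error terms are $O(j^{-1/3}\ell R_i^{-r})$ and $O(j^{1-r}\ell^{b+2+r}R_i^{-r})$. Both are $\ll\ell^{-1}R_i^{-r}$. Therefore
\begin{equation}\label{lower}
\frac1j\sum_{x\in J_2(m)}|\psi(x)|^2\gtrsim\ell^{-2}R_i^{-2r}.
\end{equation}

\medskip\noindent\textbf{(Step 3: the Schur complement is almost a sum of independent matrices.)}
For admissible $V$ and $u\in\R^\cC$, let
\[
\Psi_Vu=u\oplus(-G_\cM T_{\cM\cC}u),\qquad A(V)=H_\cC-E-T_{\cC\cM}G_\cM T_{\cM\cC}.
\]
Then $\Psi_Vu$ solves the equation on $\cM$, and $\|u\|\le\|\Psi_Vu\|\lesssim\ell^{b+1}\|u\|$. If $A(V)$ is invertible, then $G_\La=G_\cM+\Psi_VA(V)^{-1}\Psi_V^\top$.

Fix one admissible potential $V^\circ$ and write $\Psi=\Psi_{V^\circ}$. Give $\R^\cC$ the Euclidean norm $|u|=\|\Psi u\|$. From now on, quadratic forms on $\R^\cC$ are identified with symmetric operators with respect to this norm. Since $|u|\ge\|u\|$, if $A(V)$ has no eigenvalue in $[-w_M/2,w_M/2]$, then
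\begin{equation}\label{conclude}
\|G_\La\|\lesssim\ell^{2b+2}w_M^{-1}\le\ell^{2b+2}R^{2.2r}\ll L^b.
\end{equation}

Write $V-V^\circ=W=\sum_mW_m$, with $W_m$ supported in $J_2(m)$. Let $V^m=V^\circ+W_m$, which is admissible, and define
\[
Y_m=Y_m(\zeta_m)=A(V^m)-A(V^\circ).
\]
Denote by $G$ and $G^m$ the Green's functions of $\cM$ for $V$ and $V^m$. The resolvent identity gives
\begin{equation}\label{schur}
A(V)-A(V^\circ)=\Psi^\top(W-WGW)\Psi,\qquad Y_m=\Psi^\top(W_m-W_mG^mW_m)\Psi.
\end{equation}
For $m\in\cJ_i$, \eqref{upper} shows that $\|Y_m\|\lesssim\Theta^3j^6R_i^{-2r}\ll w_i$. Hence
\begin{equation}\label{later}
\sum_{i'>i}\ \sum_{m\in\cJ_{i'}}\|Y_m\|\lesssim R^{1.1}R^{-4}w_i\ll w_i.
\end{equation}

Next, $G-G^m=-G(W-W_m)G^m$, so
\[
WGW-\sum_mW_mG^mW_m=\sum_{m\ne m'}W_mGW_{m'}-\sum_mW_mG(W-W_m)G^mW_m.
\]
Distinct blocks are at distance at least $D/2$. By \eqref{medium} and Schur's test, this operator has norm $O(\ell^{2r}D^{1-r})\le R^{-r/3}$. By \eqref{upper}, $\|\one_{\operatorname{supp}W}\Psi u\|^2\le R^2w_1|u|^2$. Since $w_1\le R^{r/5}w_M$, \eqref{schur} yields
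\begin{equation}\label{additive}
\Big\|A(V)-A(V^\circ)-\sum_mY_m\Big\|\ll w_M.
\end{equation}

Define $B_i=A(V^\circ)+\sum_{i'\le i}\sum_{m\in\cJ_{i'}}Y_m$. Combining \eqref{conclude}, \eqref{later} and \eqref{additive}, we obtain
\begin{equation}\label{allannuli}
\|G_\La\|>L^b\quad\Longrightarrow\quad B_i\text{ has an eigenvalue in }[-w_i,w_i]\text{ for every }i\le M.
\end{equation}

\medskip\noindent\textbf{(Step 4: transversality.)}
For $m\in\cJ_i$, choose $x\in J_2(m)$ uniformly at random and resample $V(x)$. Let $\zeta_m'$ be the result if $m$ is still regular, and let $\zeta_m'=\zeta_m$ otherwise. The pairs $(\zeta_m,\zeta_m')$ are exchangeable, and we take them independent.

Let $\Delta$ be the resulting change in $V(x)$, and let $\widetilde G^m$ be the new value of $G^m$. By the rank-one formula, $Y_m(\zeta_m')-Y_m(\zeta_m)$ is the quadratic form
\[
u\longmapsto\gamma\,\big(\Psi_{V^m}u\big)(x)^2,\qquad\gamma=\frac{\Delta}{1+\Delta G^m(x,x)}=\Delta\big(1-\Delta\widetilde G^m(x,x)\big).
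\]
Write it as $\pm v_mv_m^\top$. Both potentials are admissible, so \eqref{upper} gives $|\Delta|/\Theta\lesssim|\gamma|\lesssim\Theta$. Also
\begin{equation}\label{close}
\|\Psi_{V^m}u-\Psi u\|=\|G^mW_m\Psi u\|\lesssim\ell^{b+1}\Theta j^3R^{-r}|u|\ll\ell^{-1}|u|.
\end{equation}
Thus $|v_m|^2\lesssim\Theta^3j^4R_i^{-2r}\le w_i/2$.

We claim that on $\cA_1$,
\begin{equation}\label{frame}
\mathcal Q_i:=\sum_{m\in\cJ_i}\E\big[v_mv_m^\top\mid\zeta_m\big]\ge\mu_iw_i,\qquad\mu_i=\Theta^{-6}R_i/D.
\end{equation}
Let $|u|=1$. By \eqref{l1} there is $y_0\in S$ with $|\Psi u(y_0)|\gtrsim\ell^{-1}$. By \eqref{close}, the same bound holds for every $\Psi_{V^m}u$.

One of the intervals $y_0\pm[R_i,2R_i]$ lies in $\La$. Remove from it the points within distance $R_i/(8K)$ of $\cC$. At most $R_i/3$ points are removed, and at most $K+1$ intervals remain. One of them has length at least $R_i/(4K)$. On $\cA_1$ it contains $J_3(m)$ for $\gtrsim R_i/D$ flexible points $m$, and these all belong to $\cJ_i$.

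For such $m$ and each $x\in J_2(m)$, the resampling is accepted with $|\Delta|\ge\rho$ with probability at least $\rho/2$. So \eqref{lower}, applied to $\Psi_{V^m}u$, gives
\[
\E\big[(v_m\cdot u)^2\mid\zeta_m\big]\gtrsim\Theta^{-1}\ell^{-2}R_i^{-2r}\gg\Theta^{-6}w_i.
\]
Summing over these $m$ proves \eqref{frame}.

\medskip\noindent\textbf{(Step 5: estimate of the probability.)}
Let $F_i$ be the event that $B_i$ has an eigenvalue in $[-w_i,w_i]$ and $\mathcal Q_i\ge\mu_iw_i$. It depends only on the $\zeta_m$ with $m\in\cJ_1\cup\dots\cup\cJ_i$. Condition on those with $m\notin\cJ_i$. By Lemma \ref{anti} and \eqref{scales}, the conditional probability of $F_i$ is at most
\[
\frac{15\,\#\cC\,\sqrt{\#\cJ_i}}{\mu_i}\lesssim\ell\,\Theta^6(R_i/D)^{-1/2}\ll R^{-1/8}.
\]
Hence $\P(F_1\cap\dots\cap F_M)\le R^{-M/8}\le L^{-r/70000}$. By \eqref{allannuli} and \eqref{frame}, after removing the conditioning,
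\[
\P(\|G_\La\|>L^b)\le\P(\cA_0^c)+\P(\cA_1^c)+L^{-r/70000}\le L^{-p}/2.\qedhere
\]
\end{proof}

\section{Elimination of the energy and proof of the localization}\label{s:loc}

\begin{thm}\label{spectral}
Assume \textup{\textbf{(A1)}}. Let $\cG\subset I_0$ be a Borel set, and suppose that $\mathbf P_L(E)$ holds for all $E\in\cG$ and all $L\ge L_0$. Then almost surely $H$ has pure point spectrum in $\cG$, and each eigenfunction with eigenvalue in $\cG$ is $O(\jp x^{-r/4})$.
\end{thm}

\begin{proof}
Let $\mu_{xy}$ be the spectral measures of $H$, and let $\mu=\sum_x\jp x^{-2}\mu_{xx}$. For $\mu$-almost every $E$, the densities $F(x,y)=d\mu_{xy}/d\mu$ do not all vanish, satisfy $|F(x,y)|\le\jp x\jp y$, and solve $(H-E)F(\cdot,y)=0$. This is Shnol's theorem; see \cite{Han19} for long-range operators. So it suffices to show that, almost surely, every solution of $H\psi=E\psi$ with $E\in\cG$ and $\psi(x)=O(\jp x)$ is $O(\jp x^{-r/4})$.

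For large $L$, choose a deterministic $L^{-r/2}$-net $\mathcal N_L\subset\cG$ of $\cG$ with $O(L^{r/2})$ points. Let $\ell=\lfloor L^{10^{-9}}\rfloor$. Consider two events.
\begin{itemize}
\item[(i)] For each $e\in\mathcal N_L$, the interval $[-L,L]$ does not contain $K+1$ disjoint $\ell$-intervals that are bad at $e$.
\item[(ii)] For each eigenvalue of $H_{[-L,L]}$, with nearest point $e\in\mathcal N_L$, all $L$-intervals in $\{2L\le|x|\le5L\}$ are good at $e$.
\end{itemize}
As in \eqref{few}, (i) fails with probability $O(L^{r/2-9(K+1)})$. By independence, (ii) fails with probability $O(L^{2-p})$. Almost surely, both hold for all large $L$.

Let $\psi\ne0$ be a solution as above. By (i) and \eqref{stable}, there are intervals $I_\pm\subset\pm[L/2,L]$ of length $\gtrsim L$ in which all $\ell$-intervals are $(E,2)$-good. Let $\Pi$ be the indicator of the interval between their midpoints. Lemma \ref{cut}, applied to $\psi/(C_\psi L)$ at both midpoints, gives
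\[
\|(H_{[-L,L]}-E)\Pi\psi\|\le\|[T,\Pi]\psi\|\le2C_\psi L^{1-3r/4}.
\]
Since $\|\Pi\psi\|$ is bounded below for large $L$, the operator $H_{[-L,L]}$ has an eigenvalue within $L^{-r/2}$ of $E$. The net point nearest to this eigenvalue is within $3L^{-r/2}$ of $E$. By (ii) and \eqref{stable}, all $L$-intervals in $\{2L\le|x|\le5L\}$ are $(E,2)$-good.

For large $|x|$, take $L=\lfloor|x|/3\rfloor$ and apply \eqref{poisson} on an $L$-interval centered at $x$. By Lemma \ref{coupling}(1), $|\psi(x)|\lesssim C_\psi L^{2-s}\ll|x|^{-r/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $U$ be the union of all open intervals $I\subset I_0$ for which there is an $L_0$ such that $\mathbf P_L(E)$ holds for all $E\in I$ and $L\ge L_0$. Put $Z=I_0\setminus U$, a closed set. Countably many such intervals cover $U$, so Theorem \ref{spectral} gives localization outside $Z$.

Let $E_0$ be an interior point of $I_0$ at which the conclusion of Theorem \ref{initial} holds, and let $L_0=\max(L(E_0),L_*)$. By \eqref{stable}, $\mathbf P_L(E)$ holds for $L_0\le L\le L_0^{1/\kappa}$ whenever $|E-E_0|\le\frac14L_0^{-(2b+s)/\kappa}$. By Theorem \ref{large}, $E_0\in U$. Thus $Z$ has measure zero.

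Finally, $\hat f$ is continuous and nonconstant, so $\Sigma$ is a union of nondegenerate intervals. Hence $\Sigma\cap U$ is dense in $\Sigma$. Since $U$ is open and the spectrum in $U$ is pure point, the eigenvalues are dense in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{edge}]
Normalize so that $\min\hat f=0$ and $\min\operatorname{supp}V(0)=0$. Then $\min\Sigma=0$ and $\bar v=\E V(0)>0$. Let $Q$ be an $L$-interval and $t=L^{-1/100}$. Let $P$ be the spectral projection of $T$ onto $[0,t]$, so that $a:=\|P\delta_x\|^2\lesssim t^c$.

We use the matrix Hoeffding inequality \cite[Theorem 1.3]{Tro12}. It states that independent centered Hermitian $k\times k$ matrices with $X_i^2\le A_i^2$, where the $A_i$ are deterministic, satisfy
\[
\P\Big(\Big\|\sum X_i\Big\|\ge u\Big)\le2k\exp\Big(-u^2\Big/\,8\Big\|\sum A_i^2\Big\|\Big).
\]
The operator $Y=\sum_{x\in Q}(V(x)-\bar v)\,P\delta_x\otimes P\delta_x$ acts in a space of dimension at most $L$, and $\sum_{x\in Q}(P\delta_x\otimes P\delta_x)^2\le a$. So $\|Y\|\le\bar v/2$ with probability at least $1-2Le^{-c/a}\ge1-L^{-p}$.

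On this event, suppose that a unit vector $\varphi\in\ell^2(Q)$ has $\langle\varphi,H\varphi\rangle\le\eps t$. Then $\|\varphi-P\varphi\|^2\le\eps$, and so
\[
\eps t\ge\langle\varphi,V\varphi\rangle\ge\bar v+\langle\varphi,Y\varphi\rangle-C\sqrt\eps\ge\bar v/2-C\sqrt\eps.
\]
This is impossible for a small constant $\eps$. Hence $\|G_Q(E)\|\le2/(\eps t)$ for $E\le\eps t/2$.

Fix $y$ and let $w(x)=(1+t^2|x-y|)^{r-3}$. Since $|w(x)/w(z)-1|\lesssim t^2\jp{x-z}^{r-3}$, we have $\|wH_Qw^{-1}-H_Q\|\lesssim t^2\ll t$. Therefore $\|wG_Qw^{-1}\|\lesssim t^{-1}$. For $|x-y|\ge L/10$ this gives $|G_Q(x,y)|\lesssim t^{-1}(t^2L)^{3-r}\ll L^{-s}$.

So $\mathbf P_L(E)$ holds for all large $L$ and all $E\in I_0$ with $E\le\eps L^{-1/100}/2$. By Theorem \ref{large}, $U$ contains a neighborhood of $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Let $\cG_n$ be the set of $E\in I_0$ such that $\mathbf P_L(E)$ holds for all $L\ge n$, and put $Z'=I_0\setminus\bigcup_n\cG_n$. This set is null by Theorem \ref{initial}, and Theorem \ref{spectral} applies to each $\cG_n$. The density of states measure is $\E\mu_{xx}$. If it is absolutely continuous on an interval $I$, then almost surely $\mu_{xx}(I\cap Z')=0$ for all $x$.
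\end{proof}

\appendix

\section{Two coupling lemmas}

Lemmas of this kind are standard in MSA; compare \cite{Shi21}.

\begin{lem}\label{coupling}
Assume \textup{\textbf{(A1)}} and let $m$ be large.

\textup{(1)} If $Q$ is an $(E,2)$-good $m$-interval, $x\in Q$, $z\notin Q$ and $|x-z|\ge m/3$, then
\[
\sum_{w\in Q}|G_Q(x,w)f(w-z)|\lesssim m^{-s}\jp{(x-z)/m}^{-r}.
\]

\textup{(2)} Let $\cM\subset\Z$ be finite, with components of length at least $m$ and at mutual distance at least $m$. If all $m$-intervals in $\cM$ are $(E,2)$-good, then
\[
|G_\cM(x,y)|\lesssim m^b\jp{(x-y)/m}^{-r},\qquad\|G_\cM\|\lesssim m^{b+1}.
\]
\end{lem}

\begin{proof}
(1) If $|w-x|<m/10$, then $|w-z|\ge|x-z|/2$. These terms contribute $O(m^{b+1}|x-z|^{-r})$, which suffices because $b+1-r<-s$. The other terms contribute at most $2m^{-s}\sum_{w\in Q}|f(w-z)|\lesssim m^{-s}\jp{(x-z)/m}^{-r}$.

(2) For each $x\in\cM$ choose an $m$-interval $Q_x\subset\cM$ containing $x$, with $\dist(x,\cM\setminus Q_x)\ge m/3$. Let $\widetilde G(x,y)=G_{Q_x}(x,y)\one_{Q_x}(y)$. Then $\widetilde G(H_\cM-E)=1+Y$, where $|Y(x,z)|\lesssim m^{-s}\jp{(x-z)/m}^{-r}$ by (1). We also have
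\[
\sum_z\jp{(x-z)/m}^{-r}\jp{(z-y)/m}^{-r}\lesssim m\,\jp{(x-y)/m}^{-r}.
\]
Since $s>1$, the series $G_\cM=\sum_{n\ge0}(-Y)^n\widetilde G$ converges and obeys the pointwise bound. Schur's test gives the norm bound.
\end{proof}

\begin{lem}\label{cut}
Assume \textup{\textbf{(A1)}}. Fix $c>0$, let $L$ be large, and let $\ell=\lfloor L^{10^{-9}}\rfloor$. Let $I\subset\La\subset\Z$, where $I$ is an interval with $cL\le\#I\le L$ in which all $\ell$-intervals are $(E,2)$-good. Suppose that $g$ is supported in $\La$, $(H_\La-E)g=0$ on $I$, and $|g(z)|\le1+\dist(z,I)/L$. If $\Pi$ is the indicator of a half-line ending at the midpoint of $I$, then $\|[T,\Pi]g\|\le L^{-3r/4}$.
\end{lem}

\begin{proof}
Let $x$ lie in the middle half of $I$. By \eqref{poisson} and Lemma \ref{coupling}(2),
\[
|g(x)|\lesssim\ell^{b+r+1}\sum_{z\notin I}|x-z|^{-r}|g(z)|\lesssim\ell^{2r}L^{1-r}.
\]
If $x_0$ is the midpoint of $I$, then $\|[T,\Pi]\delta_y\|\lesssim\jp{y-x_0}^{1/2-r}$. Therefore
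\[
\|[T,\Pi]g\|\lesssim\sum_y\jp{y-x_0}^{1/2-r}|g(y)|\lesssim\ell^{2r}L^{1-r}+L^{3/2-r}\ll L^{-3r/4}.\qedhere
\]
\end{proof}

\section{An anti-concentration lemma}

\begin{lem}\label{anti}
Let $(\zeta_i,\zeta_i')$, $1\le i\le n$, be independent exchangeable pairs. Let $Y_i$ be functions with values in the real symmetric $k\times k$ matrices. Suppose that
\[
Y_i(\zeta_i')-Y_i(\zeta_i)=\epsilon_iv_iv_i^\top,\qquad|v_i|^2\le w/2,
\]
where $\epsilon_i\in\{0,\pm1\}$ is the sign of the trace of the left side, and $v_i=0$ if $\epsilon_i=0$. Let $A=A_0+\sum_iY_i(\zeta_i)$, with $A_0$ deterministic and symmetric, and let $\mathcal Q=\sum_i\E[v_iv_i^\top\mid\zeta_i]$. Then for every $\mu>0$,
\[
\P\big(A\text{ has an eigenvalue in }[-w,w]\text{ and }\mathcal Q\ge\mu w\big)\le15\,k\sqrt n/\mu.
\]
\end{lem}

\begin{proof}
Let $F(A)=\operatorname{tr}\arctan(A/w)$, so that $|F|\le\pi k/2$. Let $A^i=A+\epsilon_iv_iv_i^\top$. Exchanging $\zeta_i$ and $\zeta_i'$ exchanges $A$ with $A^i$ and reverses the sign of $\epsilon_i$. So the $\epsilon_i$ are independent and centered, and
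\begin{equation}\label{influence}
\sum_i\E\big[\epsilon_i(F(A^i)-F(A))\big]=-2\,\E\Big[F(A)\sum_i\epsilon_i\Big]\le\pi k\sqrt n.
\end{equation}
Put $g_i=v_i^\top(A-iw)^{-1}v_i$, so that $|g_i|\le\frac12$. By the rank-one formula,
\[
\epsilon_i(F(A^i)-F(A))=\int_0^1\operatorname{Im}\frac{g_i}{1+t\epsilon_ig_i}\,dt\ge\frac49\operatorname{Im}g_i=\frac49\,v_i^\top\frac{w}{A^2+w^2}\,v_i.
\]
Thus the left side of \eqref{influence} is at least $\frac49\E\operatorname{tr}\big(w(A^2+w^2)^{-1}\mathcal Q\big)$. This trace is nonnegative, and it is at least $\mu/2$ on the event in the statement. The result follows, since $9\pi/2<15$.
\end{proof}

\section{Proof of Lemma \ref{typical}}

Assumption \textbf{(A1)} is clear. Let $\chi(n)=\xi_n/\|\xi_1\|_\infty$. It suffices to consider rational $\eps$, integer $N$, and intervals $J\subset[N,3N]$.

For $h=0$, the sum $\sum_{n\in J}\chi(n)f(n)$ has independent terms of size $O(N^{-r})$, and its mean is $\gtrsim(\#J)N^{-r}$. By Hoeffding's inequality, it falls below half its mean with probability at most $e^{-c\#J}$.

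For $|h|>N^2$, the required bound follows from \textbf{(A1)}. Let $0<|h|\le N^2$ and $\dist(J+h,0)\ge\eps N$. Then
\[
\sum_{n\in J}\chi(n)f(n+h)=\sum_{n\in J}\chi(n)f_0(n+h)+\sum_{n\in J}\chi(n)\,\xi_{|n+h|}\,|n+h|^{-r},
\]
and all terms are $O_\eps(N^{-r})$. The first sum has independent centered terms. In the second, at most one $n$ satisfies $|n+h|=n$. Divide the other terms into two groups according to whether $|n+h|>n$ or $|n+h|<n$. Within a group, different terms have different values of $\max(n,|n+h|)$. Ordered by this value, they are martingale differences.

By Azuma's inequality, the total exceeds $(\#J)^{2/3}N^{-r}$ in absolute value with probability $O(e^{-c_\eps(\#J)^{1/3}})$. For each $N$ there are $O(N^4)$ pairs $(J,h)$, and $\#J\ge N^\eps$. The Borel--Cantelli lemma gives \textbf{(A2)}. \qed

\end{document}
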